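\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\pa}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Sch}{\mathsf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Poincar\'e--Einstein Fillings]{Poincar\'e--Einstein Fillings of
Three-Manifolds of Nonnegative Scalar Curvature}
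\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}\label{intro}

Many of the basic objects of conformal geometry come from Poincar\'e
metrics. The formal theory of Fefferman and Graham \cite{FG1} is enough to
construct the GJMS operators and $Q$-curvatures, and in \cite{FG2} Juhl's
formulae for them are derived from the expansion of such a metric in normal
form. Fractional GJMS operators \cite{GZ} and the renormalized volume need
more, namely a global Einstein metric with the given conformal infinity.
Here we prove that one exists for every metric of nonnegative scalar
curvature on $S^3$. If orbifolds are allowed, one exists for every nonflat
metric of nonnegative scalar curvature on a closed orientable
three-manifold. The proof rests on a boundary estimate which holds in all
dimensions.

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension
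$n\geq 3$. A \emph{filling} of $g$ is a metric $g_+$ with
$\Ric(g_+)=-ng_+$ on the interior $X$ of a compact connected manifold $\Xb$
with boundary $M$. It is required that, for a defining function $\varrho$,
the metric $\varrho^2g_+$ extend to a $C^2$ metric on $\Xb$ inducing the
conformal class of $g$. By \cite{CDLS}, for some $\ep>0$ there is a unique
collar $\Phi:M\times[0,\ep)\to\Xb$, equal to the identity on $M$, with
\begin{equation}\label{normal}
\Phi^*g_+=r^{-2}(dr^2+h_r),\qquad h_r=g-r^2\Sch+\cdots .
\end{equation}
Here $\Sch$ is the Schouten tensor of $g$. The family $h_r$ is smooth up to
$r=0$ if $n$ is odd, and has an expansion in $r$ and $r^n\log r$ if $n$ is
even. We give $\Xb$ the smooth structure in which $\Phi$ is smooth. The
coefficient of $r^n$ is not locally determined by $g$, and the regularity
theory controls neither this coefficient nor $\ep$ in terms of $g$.

Our first two results concern existence.

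\begin{theorem}\label{ball}{\bf Existence on the ball.}
Every metric of nonnegative scalar curvature on $S^3$ has a filling on the
four-ball.
\end{theorem}

\begin{theorem}\label{three}{\bf Existence for three-manifolds.}
Let $(N,g)$ be a closed connected orientable three-manifold of nonnegative
scalar curvature which is not flat. If $\pi_1(N)$ is torsion-free, then $g$
has a filling. In general, a finite normal cover of $(N,g)$ has a filling
to which the deck group extends isometrically. Thus $(N,[g])$ is always the
conformal infinity of an Einstein orbifold.
\end{theorem}

The torsion-free case comprises $S^3$ and all connected sums of copies of
$S^1\times S^2$. We make no assertion about uniqueness, or about conformal
classes of negative Yamabe type. The analogue of Theorem~\ref{ball} for the
eight-ball is false \cite{GH}.

The next two results are a priori estimates. They apply to all fillings at
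once, whatever their topology.

\begin{theorem}\label{collar}{\bf Uniform collars.}
Let $n\geq3$ and let $\cG$ be a set of metrics on $M$ which is compact in
the $C^\infty$ topology. There is $\rho>0$ such that, for every filling of
every $g\in\cG$, the normal form \eqref{normal} exists on an embedded collar
$M\times[0,\rho]$, where $\frac12g\leq h_r\leq 2g$. Every coefficient and
every remainder in the expansion of $h_r$ is bounded, with all derivatives,
in terms of $\cG$ alone. In particular, if $n$ is odd then the $h_r$ form a
bounded set in $C^\infty(M\times[0,\rho])$.
\end{theorem}

We call $X\setminus\Phi(M\times(0,\rho))$ the \emph{core} of the filling.

\begin{theorem}\label{finite}{\bf Finiteness.}
Let $g_j\to g$ in $C^\infty$, where $g$ has nonnegative scalar curvature and
is not Ricci-flat, and let $X_j$ be any filling of $g_j$. The cores of the
$X_j$ have bounded diameter, and unit balls centered in them have volume
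bounded below. If $n=3$, the $\Xb_j$ fall into finitely many diffeomorphism
types.
\end{theorem}

No sign condition is imposed in Theorem~\ref{collar}. It shows that the
undetermined coefficient in $h_r$ is bounded in terms of the conformal
infinity, as the Schwarzian derivative of a univalent function is bounded by
the Kraus--Nehari inequality. Ricci-flat metrics must be excluded from
Theorem~\ref{finite}, since a flat torus has fillings with arbitrarily long
cores.

Existence near the round sphere was proved by Graham and Lee \cite{GL}, and
near other nondegenerate fillings by Biquard \cite{B1} and Lee \cite{L}. The
approach to global existence by degree theory is due to Anderson \cite{A2}.
He asserted Theorem~\ref{ball} for the component of the round metric, and
its analogue for $S^1\times B^3$. His argument depends on compactness up to
the boundary, which the later literature has treated as an open problem.
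Compactness was obtained under additional hypotheses by Chang--Ge \cite{CG1}
and Chang--Ge--Qing \cite{CGQ}. Existence on neighborhoods of definite size
of standard metrics on $S^3$ and $S^1\times S^2$ was obtained in \cite{CG2}.
We follow Anderson's strategy, but use no result from \cite{A2}.

The difficulty in Theorem~\ref{collar} is to see why curvature or topology
cannot accumulate very near the boundary. The reason appears on looking at
$M$ from a point $p\in X$. Set
$$
b_p(x)=\lim_{r\to0}\big[d(p,\Phi(x,r))+\log r\big],\qquad
u_p=(2e^{-b_p})^{(n-2)/2}.
$$
The \emph{visual metric} $u_p^{4/(n-2)}g$ is the limit of rescaled geodesic
spheres about $p$. It is only Lipschitz, but its scalar curvature is at most
that of the unit sphere, in the sense that
\begin{equation}\label{sub}
-c_n\Delta u_p+Ru_p\leq n(n-1)u_p^{2^*-1}
\end{equation}
weakly. Here $R$ is the scalar curvature of $g$, $c_n=4(n-1)/(n-2)$ and
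$2^*=2n/(n-2)$. Let $\omega_n=\Vol(S^n)$, and let $v(t)$ be the volume of a
ball of radius $t$ in $\Hy^{n+1}$. The normalized volume of the visual
metric satisfies
\begin{equation}\label{vol}
\Theta(p):=\frac1{\omega_n}\int_Mu_p^{2^*}\,dv_g
\leq\frac{\Vol B(p,t)}{v(t)}\leq1,\qquad t>0.
\end{equation}

Multiplying \eqref{sub} by $u_p$ and integrating recovers the inequality of
Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}, which bounds the
volume ratio below by means of the Yamabe constant of $M$. The comparison of
scalar curvature for geodesic spheres comes from those papers. Our
observation is that the differential inequality says much more than its
integral. If $p=\Phi(x,r)$ with $r$ small, then $u_p(x)$ is large. But a
solution of \eqref{sub} can be large only if it carries nearly the volume of
a whole sphere, whatever the Yamabe constant may be. So $\Theta(p)$ is nearly
$1$, and $X$ is nearly hyperbolic on a large ball about $p$.

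This argument is carried out in \S\ref{visual}. In \S\ref{collars} we
combine it with a local regularity theorem to prove Theorem~\ref{collar}. In
\S\ref{compact} we prove Theorem~\ref{finite}, and show that no interior
singularities form in fillings covered by $\R^4$. Theorems~\ref{ball} and
\ref{three} are proved in \S\ref{exist}. A theorem of Marques joins the given
metric to a conformally flat one. There \eqref{sub}, applied on the
universal cover, shows that the degree is one.

\section{Visual Metrics}\label{visual}

In this section we prove \eqref{sub} and \eqref{vol} and draw two
consequences from them.

Write $D=r\pa_r$. The curves $r\mapsto\Phi(x,r)$ are geodesics with
arclength parameter $\log r$. Prolonging them extends $\Phi$ to a smooth map
$M\times(0,\infty)\to X$. By the Gauss lemma we still have
$\Phi^*g_+=r^{-2}(dr^2+h_r)$, with $h_r$ degenerate exactly at focal points.
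Before the first focal point, set $A=\frac12h_r^{-1}\pa_rh_r$. The level sets
of $r$ have shape operator $rA-1$ with respect to $D$, and the Riccati
equation reads
\begin{equation}\label{riccati}
A'+A^2-r^{-1}A=-r^{-2}W(\cdot,D)D,
\end{equation}
where $W$ is the Weyl tensor of $g_+$. If $W=0$, this says
$(A/r)'=-r(A/r)^2$. Since $A/r\to-\Sch$ as $r\to0$, in that case $h_r$ is
determined by $g$.

In general, let $\psi=-r^{-1}\tr A$. In the notation
$V=\sqrt{\det h_r/\det g}$ of \cite{FG2}, this is $-V'/(rV)$. The trace of
\eqref{riccati} gives
\begin{equation}\label{psi}
\psi'=r^{-1}|A|^2\geq\frac rn\psi^2,\qquad \psi(0)=\frac R{2(n-1)}.
\end{equation}
Integrating shows that if $\Phi(x,\cdot)$ has no focal point with $r<r_0$,
then
\begin{equation}\label{focal}
R(x)\,r_0^2\leq4n(n-1).
\end{equation}

Fix $p\in X$ and set $b_p^r(x)=d(p,\Phi(x,r))+\log r$. By the triangle
inequality this is nondecreasing in $r$ on $(0,\infty)$.

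\begin{lemma}\label{lip}
As $r\to0$, the functions $b_p^r$ are uniformly Lipschitz and converge
uniformly to $b_p$.
\end{lemma}

\begin{proof}
The constants here may depend on $p$ and on the filling. The Hessian of
$1/r$ is $r^{-1}(g_++O(r^2))$. So we may choose a collar $\{r\leq\ep\}$, not
containing $p$, on which $1/r$ is convex. Take a minimizing unit speed
geodesic from $p$ to a point of this collar, and consider its arc after its
last visit to $\{r=\ep\}$. By convexity $r$ decreases along this arc.

Let $\eta=r^{-2}h_r(\dot x,\cdot)$ be the tangential momentum. Hamilton's
equations give
$$
\frac d{dt}|\eta|^2_{h_r}=\dot r\,(\pa_rh_r^{-1})(\eta,\eta).
$$
Initially $|\eta|\leq1/\ep$, so $|\eta|\leq C$ along the arc. Where
$d(p,\cdot)$ is differentiable, its tangential differential is $\eta$ and its
derivative along $D$ is $-(1-r^2|\eta|^2)^{1/2}$. Hence $|d_xb_p^r|\leq C$
and $0\leq Db_p^r\leq Cr^2$ almost everywhere.
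\end{proof}

\begin{proposition}\label{key}
The inequalities \eqref{sub} and \eqref{vol} hold for every $p\in X$.
\end{proposition}

\begin{proof}
Let $\phi$ be smooth, and suppose that $b_p-\phi$ has a local minimum at
$x_0$ with value $0$. Without changing the $2$-jet of $\phi$ at $x_0$, we may
assume that $b_p-\phi>0$ on $M\setminus\{x_0\}$. Use hats for the normal form
relative to $\hat g=e^{-2\phi}g$. Then $\hat r/r\to e^{-\phi}$ at the
boundary, so Lemma~\ref{lip} gives $\hat b_p=b_p-\phi$.

For small $s$, the number
$$
\min\hat b_p^s=d(p,\{\hat r=s\})+\log s
$$
is independent of $s$, since the level sets of $\hat r$ are parallel.
Therefore it equals $\min\hat b_p=0$. As $\hat b_p\leq\hat b_p^s$, the
minimum is attained at $x_0$. Thus $\hat\Phi(x_0,\cdot)$ is a shortest
geodesic from $\{\hat r=s\}$ to $p$, and it reaches $p$ at $\hat r=1$. It has
no earlier focal point. By \eqref{focal}, the scalar curvature of
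$4e^{-2\phi}g$ at $x_0$ is at most $n(n-1)$.

This is \eqref{sub} in the viscosity sense. Write it as $-\Delta u_p\leq f$
with $f$ Lipschitz. Subtracting a local $C^2$ solution of $-\Delta w=f$
leaves a continuous function which is subharmonic in the viscosity sense, and
so in the usual sense. Hence \eqref{sub} holds weakly.

Now fix a small $s$. The ball $B(p,t)$ contains all $\Phi(x,r)$ with
$e^{b_p^s(x)-t}<r<s$. As $t\to\infty$, this set has volume
$$
(1+o(1))\frac{e^{nt}}n\int_Me^{-nb_p^s}\,dv_g,
$$
while $v(t)\sim\omega_ne^{nt}/(2^nn)$. By the Bishop--Gromov theorem,
$\Vol B(p,t)/v(t)$ is nonincreasing and at most $1$. Letting $t\to\infty$ and
then $s\to0$ proves \eqref{vol}.
\end{proof}

\begin{proposition}\label{pinch}
Let $\cG$ be as in Theorem~\ref{collar}, let $X_j$ be fillings of metrics in
$\cG$, and let $p_j=\Phi_j(x_j,r_j)$ with $r_j\to0$. Then $(X_j,p_j)$
converges to $\Hy^{n+1}$ in the pointed $C^\infty$ topology.
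\end{proposition}

\begin{proof}
We first show that for each $\delta>0$,
\begin{equation}\label{sup}
\Theta(p)\leq1-\delta\quad\Longrightarrow\quad\sup u_p\leq C(\delta,\cG).
\end{equation}
Let $Y_n=n(n-1)\omega_n^{2/n}$, and let $f=u_p^{1+\tau}$ with $\tau>0$ small.
Multiplying \eqref{sub} by $u_p^{1+2\tau}$ and using H\"older's inequality
gives
$$
\frac{1+2\tau}{(1+\tau)^2}\,c_n\|df\|_{L^2}^2
\leq Y_n\Theta(p)^{2/n}\|f\|_{L^{2^*}}^2+C\|f\|_{L^2}^2 .
$$
Aubin's inequality \cite{Au} states that
$$
Y_n\|f\|_{L^{2^*}}^2\leq(1+\tau)c_n\|df\|_{L^2}^2+C_\tau\|f\|_{L^2}^2,
$$
and $C_\tau$ can be chosen uniformly on $\cG$. For $\tau$ small in terms of
$\delta$, the two inequalities give $\|f\|_{L^{2^*}}\leq C\|f\|_{L^2}$. The
right side is bounded by \eqref{vol} if $2+2\tau\leq2^*$. Thus
$u_p^{2^*-2}$ is bounded in $L^{(1+\tau)n/2}$. Regard \eqref{sub} as a linear
inequality with this potential. Since the exponent exceeds $n/2$, Moser
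iteration gives \eqref{sup}.

If $d(q,p_j)\leq T$, then $b_q(x_j)\leq b_q^{r_j}(x_j)\leq T+\log r_j$. So
\eqref{sup} shows that $\Theta\to1$ uniformly on $B(p_j,T)$ for each $T$.
Anderson proved in \cite{A1} that a bound on Ricci curvature, together with
an almost Euclidean lower bound on the volumes of small balls, gives a local
lower bound on the harmonic radius. By \eqref{vol} this applies here. As the
metrics are Einstein, every subsequence has a smoothly convergent
subsequence. All balls in the limit have volume $v(t)$, so the limit is
$\Hy^{n+1}$ by the case of equality in the Bishop--Gromov theorem.
\end{proof}

The second consequence will be used to calculate a degree.

\begin{proposition}\label{rigid}
Suppose that $R\geq0$ and that the universal cover of $(M,g)$ is conformal to
an open subset of $S^n$. Then every filling for which
$\pi_1(M)\to\pi_1(\Xb)$ is injective is hyperbolic.
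\end{proposition}

\begin{proof}
Let $\widetilde X$ be the universal cover of $X$, and let $\widetilde M$ be a
component of its boundary. By hypothesis $\widetilde M$ is the universal
cover of $M$. For $p\in\widetilde X$, define $u_p$ on $\widetilde M$ using the
distance in $\widetilde X$. Lemma~\ref{lip} still holds, because the collar
covers a compact one. It shows that $b_p\to\infty$, and so $u_p\to0$, at
infinity in $\widetilde M$. Proposition~\ref{key} also still holds: take
$\phi$ constant outside a compact set, and estimate volumes over compact
subsets of $\widetilde M$.

The function $f=(u_p-\delta)_+$ has compact support, so the sharp Sobolev
inequality of $S^n$ applies to it. Testing \eqref{sub} with $f$ and using
$R\geq0$ gives
$$
Y_n\|f\|_{L^{2^*}}^2\leq\int_{\widetilde M}\big(c_n|df|^2+Rf^2\big)
\leq n(n-1)\omega_n\Theta(p).
$$
Letting $\delta\to0$ yields $\Theta(p)\geq1$. Equality therefore holds in
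\eqref{vol}, and $\widetilde X=\Hy^{n+1}$.
\end{proof}

\section{Uniform Collars}\label{collars}

In this section we prove Theorem~\ref{collar}. Proposition~\ref{pinch} gives
no rate of convergence and no control of $\Phi$. We obtain these from a local
regularity theorem, proved by passing to a harmonic gauge and back. This is a
quantitative version of the method of \cite{CDLS}.

Fix $0<\alpha<1$. Let $C_b^{m,\alpha}=\varrho^bC^{m,\alpha}$, where H\"older
norms of tensors are taken in the complete metric. Let $\cA^c$ be the space of
functions of $(x,r)$, or families of tensors on $M$, for which
$r^{-c}\pa_x^\beta D^ju$ is bounded for all $\beta$ and $j$. The remainders
in Theorem~\ref{collar} are measured in these spaces.

Let $L=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian of $g_+$
plus $2n$. We use the following results of \cite{L}, for fillings with smooth
compactification and $0<b<n$. On vector fields, $\nabla^*\nabla+n$ is an
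isomorphism $C_b^{m+2,\alpha}\to C_b^{m,\alpha}$. On symmetric $2$-tensors,
$L$ is Fredholm of index zero between these spaces, and it is an isomorphism
if $g_+$ is hyperbolic.

For metrics $\ga$ and $\ga+k$, let $T$ be the tension field of the identity
map from $\ga+k$ to $\ga$, and set
$$
\cF(\ga,k)=\Ric(\ga+k)+n(\ga+k)+\tfrac12\cL_T(\ga+k).
$$
This is DeTurck's operator. It is quasilinear and elliptic in $k$, and its
derivative in $k$ at $(g_+,0)$ is $\frac12L$.

\begin{lemma}\label{gauge}
Let $g_+$ and $b$ be as above. Suppose that $\ga-g_+$ is small in
$C_0^{6,\alpha}$ and $k$ is small in $C_b^{2,\alpha}$. Then, in a fixed
neighborhood of $0$ in $C_b^{3,\alpha}$, there is a unique vector field $Y$
for which $F=\exp Y$ is harmonic from $\ga+k$ to $\ga$. The map $F$ is a
diffeomorphism, and
$$
\|Y\|_{C_b^{3,\alpha}}+\|F_*(\ga+k)-\ga\|_{C_b^{2,\alpha}}
\leq C\|k\|_{C_b^{2,\alpha}}.
$$
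\end{lemma}

\begin{proof}
Use the exponential map and parallel transport of $g_+$ to regard the tension
of $F$ as a $C^1$ function of $Y$ with values in $C_b^{1,\alpha}$. Its value
at $0$ has norm at most $C\|k\|$. Near $0$ its derivative is close to the
isomorphism $-(\nabla^*\nabla+n)$. The contraction principle gives $Y$ and
the estimates. Finally, $F$ is a proper local diffeomorphism homotopic to the
identity, hence a diffeomorphism.
\end{proof}

The next three statements are local. Let $U_a=\{|x|<a,\ 0<r<a\}$, a box in the
upper half-space model of $\Hy^{n+1}$, and let $e$ be the Euclidean metric on
$\R^n$. A \emph{model metric} is $\ga=r^{-2}(dr^2+q_r)$, where
$q_r=g-r^2\Sch+O(r^3)$ is smooth up to $r=0$ and is sufficiently close to $e$
in $C^7$. By the formal theory, $|\Ric(\ga)+n\ga|_\ga=O(r^3)$. The required
smallness in these statements depends only on $n$. The bounds in the
conclusions may also depend on bounds for the higher derivatives of $q_r$.

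\begin{lemma}\label{conormal}
Let $\ga$ be a model metric on $U_1$. If $k$ is sufficiently small in
$C_{3/2}^{2,\alpha}(U_1)$ and $\cF(\ga,k)=0$, then the components of $r^2k$
are bounded in $\cA^{5/2}(U_{1/2})$.
\end{lemma}

\begin{proof}
First consider a linear operator $\cL$ on $U_1$ whose coefficients are close
in $C_0^{0,\alpha}$ to those of the hyperbolic operator $\frac12L$. Cutting
off the difference outside $U_{3/4}$ gives an operator on $\Hy^{n+1}$ which
is an isomorphism for both weights $3/2$ and $5/2$. If $\chi$ is a cutoff
function which is smooth up to $r=0$, then $[\cL,\chi]$ raises the weight by
one. Applying the two isomorphisms to $\chi u$ gives, for $a'<a\leq3/4$,
\begin{equation}\label{gain}
\|u\|_{C_{5/2}^{2,\alpha}(U_{a'})}\leq
C\big(\|\cL u\|_{C_{5/2}^{0,\alpha}(U_a)}
+\|u\|_{C_{3/2}^{2,\alpha}(U_a)}\big)
\end{equation}
whenever the right side is finite.

In terms of $K=r^2k$, the equation has the form
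$$
f\big(x,r,K,r\pa K,(r\pa)^2K\big)=0,
$$
where $f$ is smooth up to $r=0$ and $f(x,r,0,0,0)=O(r^3)$. By Taylor's formula
it can be written $\cL k=-\cF(\ga,0)$ with $\cL$ as above. So \eqref{gain}
and interior Schauder estimates bound $k$ in $C_{5/2}^{m,\alpha}$ on a smaller
box, for every $m$.

Suppose the same is known for $\pa_x^\beta k$ when $|\beta|<l$, and let
$|\beta|=l$. One tangential derivative costs at most one power of $r$, so
$\pa_x^\beta k$ is bounded in $C_{3/2}^{2,\alpha}$. Differentiate the equation.
The inductive hypothesis bounds $\cL\pa_x^\beta k$ in every
$C_{5/2}^{m,\alpha}$, where $\cL$ is now the linearization at $k$. Another
application of \eqref{gain} and the Schauder estimates completes the
induction. The successive boxes can all be chosen to contain $U_{1/2}$.
\end{proof}

\begin{lemma}\label{geodesics}
Let $\ga$ be a model metric and let $r^2k$ be bounded in
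$\cA^{5/2}(U_{1/2})$. There are $\theta>0$, depending only on the bounds, and
a map $\Psi(x,r)=(y,re^\mu)$ on $U_\theta$ with the following properties.
\begin{enumerate}
\item $y-x$ is bounded in $\cA^{7/2}$ and $\mu$ is bounded in $\cA^{5/2}$.
\item $\Psi^*(\ga+k)=r^{-2}(dr^2+h_r)$, with $h_r-g+r^2\Sch$ bounded in
$\cA^{5/2}$.
\item $\Psi(x,\cdot)$ is the only geodesic $c$ of $\ga+k$, with arclength
parameter $\log r$, for which $c-(x,r)$ and $D(c-(x,r))$ are $O(r^{5/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $(y,s)$ for the coordinates on the target, and $\ga+k=s^{-2}G$. Let
$\eta$ and $\zeta$ be the momenta conjugate to $y$ and $\log s$. The
Hamiltonian $H$ is given by
$$
2H=G^{00}\zeta^2+2sG^{0i}\zeta\eta_i+s^2G^{ij}\eta_i\eta_j,
$$
where $G^{00}-1$ and $G^{0i}$ are bounded in $\cA^{5/2}$. For $\eta$ bounded
and $s$ small, solve $2H=1$ for $\zeta$ near $1$. With $s=re^\mu$ and
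$z=(y-x,\mu,\eta)$, Hamilton's equations become
$$
Dz=f(x,r,z).
$$
Here $f$ and all its derivatives in $x$, $z$ and $\log r$ are $O(r^2)$, and
$f(x,r,0)$ is bounded in $\cA^{5/2}$. Picard iteration for
$z=\int_0^rf\,dr/r$ gives a unique solution with $z\to0$ as $r\to0$, on a
uniform interval. Differentiating and using Gronwall's inequality bounds $z$
in $\cA^{5/2}$. The equation $Dy^i=sG^{0i}\zeta+s^2G^{ij}\eta_j$ then gives
(1).

The inner product of $D\Psi$ and $\pa_i\Psi$ is constant along each geodesic.
It equals $\eta_j\pa_iy^j+\zeta\pa_i\mu$, which tends to $0$. So
$\Psi^*(\ga+k)$ is in normal form, and the bound in (2) follows from (1).
Finally, a geodesic as in (3) has $\eta=O(r^{1/2})$ and $\zeta\to1$. Hence
$z\to0$ along it, and it is the solution just constructed.
\end{proof}

\begin{proposition}\label{epsreg}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let
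$g_+=r^{-2}(dr^2+h_r)$ satisfy $\Ric(g_+)=-ng_+$ on $U_3$, and suppose that
$$
\|g-e\|_{C^9}\leq\delta_0,\qquad
|(r\pa)^\beta(h_r-g)|\leq\delta_0r^{3/2}\quad\text{for }|\beta|\leq3 .
$$
Then $h_r-g+r^2\Sch$ is bounded in $\cA^{5/2}(U_\theta)$. The number
$\theta>0$ and the bounds depend only on bounds for the derivatives of $g$.
\end{proposition}

\begin{proof}
Let $\ga$ be the model metric with $q_r=g-r^2\Sch$. Cut off both $g_+-\ga$ and
the difference between $\ga$ and the hyperbolic metric, leaving them unchanged
on $U_2$. Apply Lemma~\ref{gauge} on $\Hy^{n+1}$ with $b=3/2$. On $U_1$ the
metric $F_*g_+=\ga+k$ is Einstein and has $T=0$, so $\cF(\ga,k)=0$.
Lemmas~\ref{conormal} and \ref{geodesics} now apply. Since
$Y\in C_{3/2}^{3,\alpha}$, the geodesics $F(x,\cdot)$ satisfy condition (3) of
Lemma~\ref{geodesics}. Therefore $F=\Psi$ on $U_\theta$, and (2) is the
desired conclusion.
\end{proof}

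\begin{proof}[Proof of Theorem~\ref{collar}]
We first estimate $h_r$, leaving aside the question whether $\Phi$ is
injective. Set
$$
E(\rho)=\sup_{M\times(0,\rho]}\Big(\frac\rho r\Big)^{3/2}
\sum_{i+l\leq3}\big|r^i\nabla^iD^l(h_r-g)\big|_g .
$$
For each filling, $E$ is continuous and tends to $0$ with $\rho$. It is
unchanged when $g$, $r^2$ and $\rho^2$ are multiplied by the same constant.
Fix $\delta>0$ much smaller than $\delta_0$. We claim that there is
$\rho_0>0$ such that $E(\rho_0)\leq\delta$ for all fillings of metrics in
$\cG$.

Otherwise there are fillings with $E_j(\rho_j)=\delta$ and $\rho_j\to0$.
Choose $x_j\in M$ over which the supremum is attained. Rescale so that
$\rho_j$ becomes $3$, and use normal coordinates centered at $x_j$. The
boundary metrics converge smoothly to $e$, and Proposition~\ref{epsreg}
applies. A subsequence of the $h_r^j$ therefore converges smoothly on compact
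subsets of $U_\theta$, to a limit with $h_r-e\in\cA^{5/2}$. By
Proposition~\ref{pinch} the limit metric is hyperbolic. So \eqref{riccati}
gives $h_r=e$.

Again by Proposition~\ref{pinch}, a subsequence of the local isometries
$\Phi_j|_{U_\theta}$ converges smoothly to the standard inclusion of
$U_\theta$ in $\Hy^{n+1}$, up to an isometry. Since $\Phi_j$ is obtained by
prolonging geodesics, the convergence extends to compact subsets of
$\{|x|<\theta\}\times(0,\infty)$. Thus $h_r^j\to e$ smoothly there. At $x=0$,
the expression defining $E_j$ consequently tends to $0$ uniformly on compact
subintervals of $(0,3]$. For $r<\theta$ it is at most $Cr^{1/2}$, by
Proposition~\ref{epsreg}. Hence $E_j\to0$, a contradiction. This proves the
claim.

Decrease $\rho_0$ so that the rescaled metrics of $\cG$ are close to $e$ in
normal coordinates. Proposition~\ref{epsreg} then bounds $h_r-g+r^2\Sch$ in
$\cA^{5/2}(M\times(0,\rho])$, with $\rho$ depending only on $\cG$. We may
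assume that $\frac12g\leq h_r\leq2g$ there.

Next we obtain the rest of the expansion. The tangential components of the
Einstein equation are
\begin{multline*}
D(D-n)h_r-\tr(h_r^{-1}Dh_r)\,h_r\\
=(Dh_r)h_r^{-1}(Dh_r)-\tfrac12\tr(h_r^{-1}Dh_r)\,Dh_r+2r^2\Ric(h_r).
\end{multline*}
Take the trace-free part with respect to $g$, and adjoin the trace of
\eqref{riccati}. The result is a system
\begin{equation}\label{ode}
D(D-n)\tf_gh_r=\cN_1,\qquad D(D-2)\tr_gh_r=\cN_2 .
\end{equation}
Apart from the term $2r^2\tf_g\Ric(h_r)$, the $\cN_i$ are smooth functions of
$h_r-g$, $Dh_r$ and $D^2h_r$ vanishing to second order. These arguments are
bounded in $\cA^2$. Let $c\geq5/2$ be a half-integer, and suppose that $h_r$
has an expansion in the $r^i(\log r)^l$ with bounded coefficients and with
remainder bounded in $\cA^c$. Then the $\cN_i$ have such expansions with $c+2$
in place of $c$. Integrating the ordinary differential equations \eqref{ode}
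gives the same for $h_r$. The constants of integration are bounded because
$h_r$ and $Dh_r$ are bounded at $r=\rho$. Induction on $c$ gives the asserted
estimates.

It remains to show that $\Phi$ is injective after a uniform decrease of
$\rho$. If not, there is a sequence of fillings with
$\Phi(z)=\Phi(z')=p$, where $z=(x,s)$ and $z'=(x',s')$ are distinct and
$s,s'\to0$. We omit the index. Paths in $M\times(0,\rho]$ give upper bounds
for distances in $X$, and near $z$ the rescaled metric converges to that of
the upper half-space. Hence
$$
b_p(y)\leq\log\frac{s^2+d(x,y)^2}s+o(1)
$$
uniformly for $d(x,y)/s$ bounded. Set
$$
\beta_z(y)=\Big(\frac{2s}{s^2+d(x,y)^2}\Big)^n .
$$
Then $\int\beta_z\to\omega_n$ and $\int(\beta_z-u_p^{2^*})_+\to0$. Since
$\int u_p^{2^*}\leq\omega_n$, it follows that $u_p^{2^*}-\beta_z\to0$ in
$L^1$. The same holds for $z'$, so $\beta_z-\beta_{z'}\to0$ in $L^1$. This
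forces $s'/s\to1$ and $d(x,x')/s\to0$. The short geodesic from $z$ to $z'$ is
then mapped by $\Phi$ to a geodesic loop at $p$ whose length tends to $0$.
This contradicts Proposition~\ref{pinch}.
\end{proof}

\section{Compactness}\label{compact}

In this section we turn from the collar to the core. The use of mean curvature
to bound the core goes back to Witten--Yau \cite{WY} and Cai--Galloway
\cite{CaG}.

\begin{proof}[Proof of Theorem~\ref{finite}]
It suffices to prove the assertions along a subsequence of any given
subsequence. By Theorem~\ref{collar} we may assume that the collars converge to
an Einstein metric in normal form relative to $g$. In the limit, the
hypersurface $\{r=\rho/2\}$ has mean curvature $H=n+r^2\psi$ with respect to
the normal pointing to infinity. By \eqref{psi} we have $H\geq n$, with strict
inequality wherever $\Sch\neq0$.

Move this hypersurface inward for a short time with normal speed $H-n$. The
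function $H-n$ satisfies a linear parabolic equation, so the strong maximum
principle gives a hypersurface $\Sigma$ on which $H>n$. Choose $d$ with
$n\coth d<\min_\Sigma H$. The same inequality holds in $X_j$ for large $j$. By
mean curvature comparison, every point on the compact side of $\Sigma$ is
within distance $d$ of $\Sigma$. This bounds the diameter of the core. The
volume bound follows by Bishop--Gromov comparison with a ball in the collar.

Now let $n=3$. Alter the metrics in the collar so that they are products near
$r=\rho/2$, and double along that hypersurface. The resulting closed
four-manifolds have bounded Ricci curvature and diameter, and volume bounded
below. Cheeger and Naber \cite{CN} proved that on a four-manifold with bounded
Ricci curvature, the $L^2$ norm of the curvature on a unit ball is bounded in
terms of a lower bound for its volume. The theorem of Anderson--Cheeger
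\cite{AC} therefore applies. A subsequence converges to an orbifold, smoothly
away from finitely many points, and its members are obtained from the limit by
replacing neighborhoods of those points with fixed smooth pieces. None of the
points lies in the altered collar. So the two halves are also of fixed
diffeomorphism type along the subsequence.
\end{proof}

Singular points can be excluded by topology, as in \cite{A2} and \cite{CG1}.
The following argument is that of \cite{CG1}.

\begin{lemma}\label{nobubble}
Let $Z$ be a complete Ricci-flat four-manifold with Euclidean volume growth.
If every compact domain in $Z$ embeds smoothly in $\R^4$, then $Z$ is flat.
\end{lemma}

\begin{proof}
By \cite{CN} and scaling, the curvature of $Z$ is square integrable. By
\cite{BKN}, $Z$ is then asymptotically locally Euclidean, with one end modeled
on $\R^4/\Lambda$. If $\Lambda$ is trivial, then $Z$ is flat by the
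Bishop--Gromov theorem. Suppose it is not.

A large domain $Z_0\subset Z$ with boundary $S^3/\Lambda$ embeds in $S^4$. The
Mayer--Vietoris sequence shows that $Z_0$ is a rational homology ball. So its
Euler characteristic is $1$ and its signature is $0$. The Gauss--Bonnet and
signature formulae for $Z$ (see \cite{N}) then give
$$
3\,|\eta(S^3/\Lambda)|\leq2\big(1-|\Lambda|^{-1}\big),
$$
where $\eta$ is the eta invariant of the signature operator. Crisp and Hillman
\cite{CH} proved that a nontrivial spherical space form can embed in $S^4$
only if $\Lambda$ is the quaternion group of order $8$ or the binary
icosahedral group. For these groups $|\eta|$ is $3/4$ and $361/180$
respectively. Both values violate the inequality.
\end{proof}

\begin{proposition}\label{proper}
In Theorem~\ref{finite}, suppose that $n=3$ and that the universal cover of
each $X_j$ is diffeomorphic to $\R^4$. After passing to a subsequence, there
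are a filling $(X,g_+)$ of $g$ and diffeomorphisms $\phi_j:\Xb\to\Xb_j$ such
that $\phi_j\circ\Phi=\Phi_j$ on a fixed collar and
$$
\varrho^2\phi_j^*g_{+,j}\to\varrho^2g_+\qquad\text{in }C^\infty(\Xb).
$$
\end{proposition}

\begin{proof}
Curvature is bounded on the collars. Suppose it is unbounded on the cores.
Rescale the universal covers about points of maximal curvature, so that this
maximum becomes $1$. Balls in a cover have at least the volume of their
images. So Theorem~\ref{finite} and the Bishop--Gromov theorem give a smooth
limit which is complete, Ricci-flat, nonflat and of Euclidean volume growth.
Its compact domains embed in $\R^4$, contrary to Lemma~\ref{nobubble}.

Thus the $X_j$, based at points of their cores, subconverge smoothly to a
complete Einstein manifold $X$. By Theorem~\ref{collar} we may assume that the
$h_r^j$ converge in $C^\infty(M\times[0,\rho])$ and that the $\Phi_j$ converge
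to an embedding $\Phi$ of $M\times(0,\rho)$. The complement of its image is
compact by the diameter bound, so $X$ is a filling of $g$. On
$\{\rho/4\leq r\leq\rho/2\}$, the maps realizing the convergence differ from
$\Phi_j\circ\Phi^{-1}$ by maps converging smoothly to the identity.
Interpolating between the two there gives $\phi_j$.
\end{proof}

\section{Existence}\label{exist}

In this section we prove Theorems~\ref{ball} and \ref{three}. Until the last
step we assume that the given metric on $N$ has positive scalar curvature.

Marques \cite{M} proved that such a metric can be joined, through metrics of
positive scalar curvature, to one of his canonical metrics. These are locally
conformally flat, being conformal connected sums of round space forms with
handles attached. Let $g^t$, $0\leq t\leq1$, be such a path, with $g^0$
canonical and $g^1$ the given metric. We may take it smooth in $t$.

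By Klein's combination theorem (see also \cite{SY}), $(N,[g^0])=\Omega/\pi$,
where $\Omega\subset S^3$ is a simply connected domain and
$\pi\cong\pi_1(N)$ is a Kleinian group. By Selberg's lemma, $\pi$ has a
torsion-free normal subgroup $\pi'$ of finite index. We take $\pi'=\pi$ if
$\pi$ is torsion-free. Set
$$
M=\Omega/\pi',\qquad\Gamma=\pi/\pi',\qquad\Xb_0=(\Hy^4\cup\Omega)/\pi',
$$
and regard the $g^t$ as $\Gamma$-invariant metrics on $M$. Apply
\eqref{focal} to shortest geodesics from a level set of $r$. It shows that
every point of the complete manifold $X_0$ lies within bounded distance of the
collar. So $\Xb_0$ is compact, and $X_0$ is a hyperbolic filling of $g^0$.

Call a filling of a metric on $M$ \emph{admissible} if $\Xb$ is diffeomorphic
to $\Xb_0$. Its universal cover is then $\R^4$, and $\pi_1(M)\to\pi_1(\Xb)$ is
an isomorphism. An admissible filling is determined by its family $h_r$.
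Indeed, Einstein metrics are real analytic. An isometry between two collars
lifts to their connected preimages in the universal covers, and extends
uniquely to those covers by Myers' theorem \cite[Ch.~VI, \S6]{KN}. By
uniqueness the extension descends. For the same reason, $\Gamma$ extends to an
isometric action on $X$ if $h_r$ is $\Gamma$-invariant.

We therefore let $\cM$ be the set of families $(h_r)_{r\geq0}$ arising from
admissible fillings. Give it the metrizable topology of smooth convergence on
compact subsets of $M\times[0,\infty)$, and let $\Pi$ be the map
$(h_r)\mapsto h_0$. Proposition~\ref{proper} shows that $\Pi$ is proper over
the metrics of positive scalar curvature. Our task is to find a
$\Gamma$-invariant point of $\Pi^{-1}(g^1)$.

We first describe $\cM$ locally. Fix $m\in\cM$, represented by a filling
$(X,g_+)$ of a metric $g_*$ of positive scalar curvature. Let $\chi(r)$ be a
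cutoff function supported in the collar and equal to $1$ near $r=0$. For $g$
near $g_*$, set
$$
\ga_g=g_++\chi r^{-2}\big[(g-r^2\Sch_g)-(g_*-r^2\Sch_{g_*})\big].
$$
Since $\cF(\ga_g,0)=O(r^3)$, the map $(g,k)\mapsto\cF(\ga_g,k)$ is $C^1$ from
a neighborhood of $(g_*,0)$ in $C^{10}\times C_{5/2}^{2,\alpha}$ to
$C_{5/2}^{0,\alpha}$. Let $\cZ$ be the set of its zeros with $g$ smooth, with
the topology of $C^\infty\times C_{5/2}^{2,\alpha}$.

For $(g,k)\in\cZ$, the Bianchi identity gives $\Delta T+\Ric(T)=0$ in the
metric $\ga_g+k$. Near $(g_*,0)$ this metric has negative Ricci curvature, and
$T\to0$ at infinity. So $T=0$ by the maximum principle, as in \cite{GL}. Thus
$\ga_g+k$ is an admissible filling of $g$, and defines a point
$\iota(g,k)\in\cM$.

\begin{lemma}\label{chart}
The map $\iota$ is a homeomorphism from a neighborhood of $(g_*,0)$ in $\cZ$
onto a neighborhood of $m$.
\end{lemma}

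\begin{proof}
After rescaling, Lemmas~\ref{conormal} and \ref{geodesics} apply to $\ga_g+k$
on boxes of a fixed small size. They show that its normal collar is the map
$\Psi$, and they give uniform bounds for $\Psi$ along any convergent sequence
in $\cZ$. By Lemma~\ref{geodesics}(3), every limit of these collars is the
collar of the limit metric. Together with interior regularity and
Theorem~\ref{collar}, this shows that $\iota$ is continuous.

To prove injectivity near $(g_*,0)$, suppose that $(g_j,k_j)$ and $(g_j,k_j')$
both tend to $(g_*,0)$ and have the same image. There are isometries $F_j$ from
$\ga_{g_j}+k_j$ to $\ga_{g_j}+k_j'$ which equal $\Psi_j'\circ\Psi_j^{-1}$ on a
fixed collar. They converge to the identity on compact subsets of the collar.
Being isometries between convergent metrics, they do so on all compact subsets
of $X$. By Lemma~\ref{geodesics}(1), $F_j=\exp Y_j$ with $Y_j$ bounded in
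$C_{5/2}^{4,\alpha}$. Hence $Y_j\to0$ in $C_{3/2}^{3,\alpha}$. Both $F_j$ and
the identity are harmonic from $\ga_{g_j}+k_j$ to $\ga_{g_j}$. By the
uniqueness in Lemma~\ref{gauge}, they agree for large $j$, and $k_j=k_j'$.

Since $L$ is Fredholm, $\cF$ is locally proper in $k$. Thus if
$(g_j,k_j)\in\cZ$ lie in a small closed neighborhood of $(g_*,0)$ and the $g_j$
converge, then a subsequence of the $k_j$ converges. It follows that $\iota$
maps such a neighborhood homeomorphically onto its image.

Finally let $m_j\to m$, with boundary metrics $g_j$. Any limit supplied by
Proposition~\ref{proper} has the same family $h_r$ as $m$, and so is $(X,g_+)$.
Hence $m_j$ is represented by $\ga_{g_j}+k_j$ on $X$, where $r^2k_j=O(r^3)$ and
$r^2k_j\to0$ smoothly up to the boundary. In particular $k_j\to0$ in
$C_{5/2}^{2,\alpha}$. Lemma~\ref{gauge} with $b=5/2$ transforms these metrics
into points of $\cZ$ tending to $(g_*,0)$. By Lemma~\ref{geodesics}(3) their
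images are still the $m_j$. So the image of $\iota$ is a neighborhood of $m$.
\end{proof}

Let $\cK$ be the kernel of $L$ on $C_{5/2}^{2,\alpha}$. Since
$C_{5/2}^{0,\alpha}\subset L^2$ and the index is zero, the range of $L$ is the
$L^2$-orthogonal complement of $\cK$. The next lemma shows that variations of
the boundary metric make up for this cokernel. The idea is Anderson's, and the
unique continuation involved is due to Biquard \cite{B2} and
Anderson--Herzlich \cite{AH}. We include a proof.

\begin{lemma}\label{trans}
There is a natural injective linear map $\kappa\mapsto\sigma$ from $\cK$ to
smooth trace-free symmetric $2$-tensors on $M$ such that
\begin{equation}\label{pairing}
\Big\langle\frac d{dt}\Big|_{t=0}\cF(\ga_{g_*+t\sigma},0),\,\kappa
\Big\rangle_{L^2(X)}=-\frac32\int_M|\sigma|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The trace and divergence of $\kappa$ lie in the $L^2$ kernels of the Hodge
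Laplacian plus $6$, so they vanish. The proof of Lemma~\ref{conormal}, applied
to the linear equation $L\kappa=0$, shows that $r^2\kappa\in\cA^{5/2}$.

We remove the normal components of $\kappa$ on the collar. For
$Y=fD+Y^i\pa_i$ we have
$$
(\cL_Yg_+)(D,D)=2Df,\qquad
(\cL_Yg_+)(D,\pa_i)=\pa_if+r^{-2}(h_r)_{ij}DY^j .
$$
Integrating from $r=0$, we find $f\in\cA^{5/2}$ and $Y^i\in\cA^{7/2}$ such that
$$
k:=\kappa-\cL_Yg_+=r^{-2}\dot h_r
$$
is tangential, with $\dot h_r\in\cA^{5/2}$. The tangential part of $\cL_Yg_+$
lies in $r^{-2}(-2fg_*+\cA^{7/2})$. The tensor $k$ solves the linearized
Einstein equation, so $\dot h_r$ solves the linearization of \eqref{ode}. Hence
$\dot h_r\in r^3\sigma+\cA^{9/2}$ with $\sigma$ trace-free. This defines
$\sigma$.

Let $\dot\ga$ be the derivative of $\ga_{g_*+t\sigma}$. It is tangential and
equals $r^{-2}(\sigma+O(r^2))$. The derivative in \eqref{pairing} is
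$\frac12L\dot\ga-\frac12\cL_{\dot T}g_+$, where $\dot T$ is a combination of
the divergence of $\dot\ga$ and the gradient of its trace. Since $\sigma$ is
trace-free, $|\dot T|=O(r)$. Integrate by parts over $\{r>\ep\}$, whose
boundary has area $O(\ep^{-3})$. As $\kappa$ is divergence-free, the Lie
derivative contributes $O(\ep^{1/2})$. The other term contributes
$$
\frac12\int_{r=\ep}\big(\langle\nabla_D\dot\ga,\kappa\rangle
-\langle\dot\ga,\nabla_D\kappa\rangle\big)
=-\frac32\int_M|\sigma|^2+O(\ep^{1/2}).
$$
This proves \eqref{pairing}.

Now suppose that $\sigma=0$. The linearization of \eqref{ode} has no indicial
root larger than $3$, so $k$ vanishes to infinite order at $r=0$. We show that
it vanishes near $r=0$. Let $w$ be the variation of the curvature tensor in the
direction $k$. Linearize the Riccati equation, and the equation
$\Delta\mathrm{Rm}=\mathrm{Rm}*\mathrm{Rm}$ for Einstein metrics. This gives
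\begin{equation}\label{system}
\begin{gathered}
\nabla_D\nabla_Dk=a_1*\nabla_Dk+a_2*k+a_3*w,\\
|\nabla^*\nabla w|\leq C\big(|w|+|k|+|\nabla k|+|\nabla^2k|\big),
\end{gathered}
\end{equation}
where the $a_i$ are bounded with all covariant derivatives.

Write $\|u\|_{j,\tau}=\sum_{i\leq j}\|r^{-\tau}\nabla^iu\|_{L^2}$. Let $u$ be
supported in a thin collar and vanish to infinite order at $r=0$. For large
$\tau$,
\begin{equation}\label{carleman}
\tau\|u\|_{2,\tau}\leq C\|\nabla_Du\|_{2,\tau},\qquad
\sum_{j\leq2}\tau^{3/2-j}\|u\|_{j,\tau}\leq C\|\nabla^*\nabla u\|_{0,\tau}.
\end{equation}
The first estimate follows by integrating by parts along $D$ and commuting
derivatives. For the second, note that $-\log r$ has unit gradient and Hessian
$g_+-(d\log r)^2+O(r^2)$. It therefore satisfies H\"ormander's
pseudoconvexity condition uniformly. So the elliptic Carleman estimate
\cite[\S8.3]{H} holds with a uniform constant on balls of a fixed small
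radius. Lower order terms, and commutators with a partition of unity, are
absorbed for large $\tau$.

Let $\chi_1$ be a cutoff supported in this collar and equal to $1$ for
$r\leq r_1$. From \eqref{system} and \eqref{carleman} we obtain
\begin{align*}
\|\chi_1k\|_{2,\tau}&\leq C\tau^{-2}\|\chi_1w\|_{2,\tau}+Cr_1^{-\tau},\\
\tau^{-1/2}\|\chi_1w\|_{2,\tau}&\leq C\|\chi_1k\|_{2,\tau}+Cr_1^{-\tau}.
\end{align*}
Thus $\|\chi_1k\|_{2,\tau}\leq Cr_1^{-\tau}$ for all large $\tau$, and $k=0$
for $r<r_1$.

We now have $\kappa=\cL_Yg_+$ near infinity. This equation expresses
$\nabla^2Y$ linearly in terms of $Y$ and $\nabla\kappa$. So a germ of a
solution extends to any normal ball about its base point, by an ordinary
differential equation along radial geodesics. The extension is again a
solution, because $g_+$ and $\kappa$ are real analytic. Hence $Y$ continues
along all paths, and extends to the universal cover of $X$. The extension is
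invariant under the deck group on the connected preimage of the collar, and so
everywhere. Thus $\kappa=\cL_Yg_+$ on $X$, with $|Y|=O(r^{5/2})$. Since
$\kappa$ is divergence-free, integration by parts gives $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{ball} and \ref{three}]
Let $\cM^\Gamma$ be the set of $\Gamma$-invariant points of $\cM$. If
$m\in\cM^\Gamma$, then $\Gamma$ acts isometrically on $X$ and $\iota$ is
equivariant. Since $\iota$ is injective, it identifies a neighborhood of $m$ in
$\cM^\Gamma$ with the invariant points of $\cZ$ near $(g_*,0)$. From now on all
tensors are taken $\Gamma$-invariant. On such tensors $L$ still has index
zero.

Let $S_m$ be the image of the invariant part of $\cK$ under the map of
Lemma~\ref{trans}. By \eqref{pairing}, the derivative of $\cF(\ga_g,k)$ at
$(g_*,0)$ is surjective on $S_m\oplus C_{5/2}^{2,\alpha}$. After shrinking the
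chart, this holds throughout it.

The part of $\cM^\Gamma$ over the path $g^t$ is compact. Cover it by finitely
many such charts, and let $S$ be the sum of the corresponding
finite-dimensional spaces $S_m$. Prolong the path slightly beyond its
endpoints. For a connected open neighborhood $B$ of $[0,1]\times\{0\}$ in
$\R\times S$, set
$$
\cM_B=\{(t,\sigma,m)\in B\times\cM^\Gamma:\ \Pi(m)=g^t+\sigma\}.
$$
If $B$ is small, the metrics $g^t+\sigma$ have positive scalar curvature, so
the projection $\cM_B\to B$ is proper. By properness we may also assume that
the chosen charts cover $\cM_B$. The implicit function theorem then shows that
$\cM_B$ is a topological manifold without boundary, of the same dimension as
$B$. The projection therefore has a degree modulo $2$.

By Proposition~\ref{rigid}, every admissible filling of $g^0$ is hyperbolic.
Its family $h_r$ is then determined by $g^0$, by \eqref{riccati}. So the fiber
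over $(0,0)$ is the single point given by $X_0$. There $L$ is an isomorphism,
and the projection is a local homeomorphism. The degree is thus $1$, and the
projection is onto. In particular $g^1$ has a $\Gamma$-invariant admissible
filling.

Finally, suppose only that the given metric $g$ has nonnegative scalar
curvature and is not flat. For small positive times, the Ricci flow starting at
$g$ has positive scalar curvature. These metrics lie in one path component, so
the preceding argument applies to all of them with the same $M$, $\Gamma$ and
$X_0$. Let the time tend to $0$. Proposition~\ref{proper} gives an admissible
filling of $g$, whose family $h_r$ is $\Gamma$-invariant.

If $\pi_1(N)$ is torsion-free, then $M=N$. This completes the proof of
Theorem~\ref{three}. If $N=S^3$, then $\Xb$ is diffeomorphic to the closed
ball. Every diffeomorphism of $S^3$ extends over the ball by Cerf's theorem
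\cite{Ce}, so the identification of the boundary may be taken to be the
standard one. This proves Theorem~\ref{ball}.
\end{proof}

\end{document}
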